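# The Wiener Criterion for Fully Nonlinear Uniformly Elliptic Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the regular boundary points of an arbitrary bounded open set for fully nonlinear uniformly elliptic equations $F(D^2u,x)=0$ by a Wiener criterion. The operator need not be convex, homogeneous or differentiable, and it may be merely measurable in $x$. We also prove that continuous boundary data are resolutive whenever the comparison principle holds. For homogeneous operators we prove the Kellogg property, and we show that lower order terms with quadratic growth in the gradient do not change the criterion.

## 1. Introduction

This paper concerns the Dirichlet problem
$$F(D^2u,x)=0\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega,\tag{1.1}$$
where $\Omega\subset\mathbb R^n$ $(n\ge2)$ is any bounded open set and $g\in C(\partial\Omega)$. Throughout, $F$ is defined and measurable for $x\in\mathbb R^n$, and
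$$F(0,x)=0,\qquad \mathcal M^-(M-N)\le F(M,x)-F(N,x)\le\mathcal M^+(M-N).\tag{1.2}$$
Here $\mathcal M^\pm$ are the Pucci operators with constants $0<\lambda\le\Lambda$. The dual operator $F^*(M,x)=-F(-M,x)$ also satisfies (1.2). We call $F$ *homogeneous* if $F(tM,x)=tF(M,x)$ for $t>0$. The model examples are linear and Isaacs operators with measurable coefficients:
$$a^{ij}(x)u_{ij},\qquad \inf_\alpha\sup_\beta a^{ij}_{\alpha\beta}(x)u_{ij}.$$

Lian, Wang and Zhang [LWZ] developed a pointwise boundary regularity theory for such equations, seeking the weakest assumptions at each order of smoothness. Their conditions on $\partial\Omega$ are sufficient ones, and at the lowest order they use an exterior cone. We find the necessary and sufficient condition at that order.

Let $\operatorname{cap}^h_F(E;x_0,r)$ be the infimum over $B_r(x_0)$ of the capacitary potential of $E\cap\overline{B}_r(x_0)$ in $B_{2r}(x_0)$ with height $h$ (Definition 2.3). We prove the following.

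- **Wiener criterion.** A point $x_0\in\partial\Omega$ is regular if and only if, for every $h>0$,
$$\sum_{k\ge0}\operatorname{cap}^h_F(\Omega^c;x_0,2^{-k})=\sum_{k\ge0}\operatorname{cap}^h_{F^*}(\Omega^c;x_0,2^{-k})=\infty .$$
For homogeneous $F$ it suffices to take $h=1$.
- **Resolutivity.** Under the comparison principle, the upper and lower Perron solutions agree for all $\Omega$ and $g$.
- **Kellogg property.** For homogeneous $F$, the irregular points are covered by countably many polar sets.
- **General forms.** For homogeneous $F$, lower order terms of natural growth do not affect the criterion.

For the Laplacian the criterion is due to Wiener [W]. Littman, Stampacchia and Weinberger [LSW] extended it to linear equations in divergence form. For the $p$-Laplacian, Maz'ya [Ma] proved sufficiency and Kilpeläinen and Malý [KM] proved necessity for all $p$. Labutin [La] treated the $k$-Hessian equations.

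In nondivergence form the regular points depend on the operator, as Miller [Mi] showed, so the capacity must depend on it too. Bauman [B] found a Wiener test for linear operators with continuous coefficients. The closest work to ours is that of Lee and Lee [LL], on homogeneous operators independent of $x$. They proved sufficiency, and they proved necessity under a concavity assumption and a restriction on the fundamental solution.

Necessity is the difficult direction. The usual proofs either add potentials or estimate a supersolution by its Riesz measure. Here a sum of supersolutions need not be a supersolution, and there is no Riesz measure. With measurable coefficients even uniqueness can fail [N].

Our idea is to subtract potentials. Let $V$ be the potential of $\Omega^c$ at a fixed scale, and let $\varphi$ be a competitor for the capacity at a smaller scale. The minimality of $V$ makes $(V-\varphi-t)^+$ a Pucci subsolution *across* $\Omega^c$ for every $t\ge0$. Since $V$ also obeys the weak Harnack inequality, its oscillation decays up to the error $\varphi$. The increments $\delta_k$ of $\inf_{B_{2^{-k}}}V$ therefore satisfy
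$$\delta_{k+N}\le\tfrac12\delta_k+C\operatorname{cap}^h_F(\Omega^c;x_0,2^{-k})$$
for a universal $N$, and this can be summed.

Sections 2 and 3 contain definitions and preliminary results. The four results above are proved in Sections 4–7. Section 8 evaluates the criterion for Lebesgue spines.

**Notation 1.1.** We omit the center of a ball when it is clear. Unless stated otherwise, $c,C>0$ depend only on $n,\lambda,\Lambda$. We write $v_*(x)=\lim_{r\to0}\inf_{B_r(x)}v$ and
$$[v]_B=\Big(\frac1{|B|}\int_B|v|^{\varepsilon_0}\Big)^{1/\varepsilon_0},$$
where $\varepsilon_0$ is the exponent in Lemma 3.2.

## 2. Notions and terminology

We use $L^n$-viscosity solutions, as in [CCKS, LWZ].

**Definition 2.1.** A function $\varphi\in C(D)$ is a *supersolution*, written $\varphi\in\mathcal S(D)$, if there is no ball $B\subset D$, $\psi\in W^{2,n}(B)$ and $\epsilon>0$ such that $F(D^2\psi,x)\ge\epsilon$ a.e. in $B$ and $\varphi-\psi$ has a local minimum in $B$. A function $u$ is a *subsolution* if $-u$ is a supersolution for $F^*$. A *solution* is both.

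An upper semicontinuous $w$ is a *Pucci subsolution* if $\mathcal M^+(D^2w)\ge0$ in the viscosity sense with $C^2$ test functions. In that case $-w$ is a *Pucci supersolution*.

**Definition 2.2.** The upper and lower *Perron solutions* are
$$\overline Hg=\inf\{\varphi\in\mathcal S(\Omega):\ \liminf\varphi\ge g\text{ on }\partial\Omega\},$$
$$\underline Hg=\sup\{u\text{ subsolution in }\Omega:\ \limsup u\le g\text{ on }\partial\Omega\}.$$
Thus $\underline H_Fg=-\overline H_{F^*}(-g)$. A point $x_0\in\partial\Omega$ is *regular* if $\overline Hg$ and $\underline Hg$ both tend to $g(x_0)$ at $x_0$ for every $g\in C(\partial\Omega)$.

The *comparison principle* holds in $\Omega$ if $u\le\varphi$ for every subsolution $u$ and supersolution $\varphi$ with $\limsup(u-\varphi)\le0$ on $\partial\Omega$. It holds, for example, when $F$ is independent of $x$; see [CC, Theorem 5.3] and [CCKS, Proposition 2.9].

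**Definition 2.3.** For a bounded function $\gamma$ on an open set $D$, put
$$R(\gamma,D)=\inf\{\varphi\in\mathcal S(D):\ \varphi\ge\gamma\}.$$
The functions $\varphi$ in this infimum are called *admissible*. For a closed set $E$ and $h>0$, the *potential* and the *capacity* are
$$V^h_{E,r}=R\big(h\mathbf 1_{E\cap\overline B_r(x_0)},B_{2r}(x_0)\big),\qquad \operatorname{cap}^h_F(E;x_0,r)=\inf_{B_r(x_0)}V^h_{E,r}.$$
The *Wiener sum* is
$$W^h_F(x_0)=\sum_{k\ge0}\operatorname{cap}^h_F(\Omega^c;x_0,2^{-k}).$$
For homogeneous $F$ these quantities are linear in $h$, and we omit $h$ when $h=1$. In that case a compact set $K$ is *$F$-polar* if $R(\mathbf 1_K,D)=0$ in $D\setminus K$ for some ball $D\supset K$.

**Remark 2.4.** For the Laplacian, $\operatorname{cap}(E;x_0,r)$ is comparable to $r^{2-n}$ times the classical capacity of the condenser $(E\cap\overline B_r,B_{2r})$. So $W_\Delta$ is Wiener's series.

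## 3. Preliminary results

**Lemma 3.1.**

(a) Being a supersolution is a local property. It is preserved by finite minima and by locally uniform limits.

(b) If $\psi\in W^{2,n}_{\rm loc}$ and $F(D^2\psi,x)\le0$ a.e., then $\psi$ is a supersolution. If $\varphi$ is a supersolution and $\psi\in W^{2,n}_{\rm loc}$ satisfies $\mathcal M^+(D^2\psi)\le0$ a.e., then $\varphi+\psi$ is a supersolution.

(c) Every supersolution is a Pucci supersolution, and so obeys the minimum principle.

(d) Let $\varphi\in\mathcal S(\Omega\cap B)$ satisfy $\liminf\varphi\ge t$ on $\partial\Omega\cap B$. Then $\min(\varphi,t)$, extended by $t$ to $B\setminus\Omega$, belongs to $\mathcal S(B)$.

*Proof.* The statement on limits and the first statement of (b) are in [CCKS, Theorem 3.8 and Lemma 2.5]. The rest of (a)–(c) follows from the definition and (1.2). In (d) the extension is continuous. A test function touching it from below outside $\Omega$ also touches the constant $t$ from below. ∎

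**Lemma 3.2.** There is $\varepsilon_0=\varepsilon_0(n,\lambda,\Lambda)\in(0,1)$ with the following property. Let $v\ge0$ be a locally bounded Pucci supersolution in $B_r$, and let $w\ge0$ be a bounded Pucci subsolution in $B_r$. For $\tau,\tau'\in(0,1)$,
$$[v]_{B_{\tau r}}\le C\inf_{B_{\tau'r}}v,\tag{3.1}$$
$$\sup_{B_{\tau r}}w\le C[w]_{B_r},\tag{3.2}$$
where $C$ depends also on $\tau,\tau'$.

For continuous functions this is [CC, Theorem 4.8] combined with a covering argument. The semicontinuous case follows by inf- and sup-convolution.

In the next three lemmas, $R=R(\gamma,D)$. This function is bounded and upper semicontinuous. The local replacement argument below comes from Perron's method; compare [I].

**Lemma 3.3.**

(a) If $R\ge m$ in $B_r\subset D$, then (3.1) holds for $v=R-m$.

(b) Let $B\Subset D$ be a ball and $\chi\in\mathcal S(B)\cap C(\overline B)$. If $\chi\ge\gamma$ in $B$ and $\chi>R$ on $\partial B$, then $\chi\ge R$ in $B$.

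(c) Let $D'\subset D$ be open, $\varphi\in\mathcal S(D')$ and $\varphi\ge\gamma$ in $D'$. Then $(R-\varphi)^+$ is a Pucci subsolution in $D'$.

*Proof.* (a) For admissible $\varphi$,
$$[R-m]_{B_{\tau r}}\le[\varphi-m]_{B_{\tau r}}\le C\inf_{B_{\tau'r}}(\varphi-m).$$
Take the infimum over $\varphi$.

(b) By compactness, a finite minimum $\Phi$ of admissible functions satisfies $\Phi<\chi$ on $\partial B$. The function equal to $\min(\Phi,\chi)$ in $B$ and to $\Phi$ elsewhere is admissible.

(c) Suppose that $\psi\in C^2$ touches $w=(R-\varphi)^+$ from above at $z$ and $\mathcal M^+(D^2\psi(z))<0$. We may assume that the touching is strict. If $w(z)=0$, then $\psi$ has a local minimum at $z$, which is impossible. So $\psi>0$ and $\mathcal M^+(D^2\psi)<0$ on a small closed ball $\overline B\subset D'$ centered at $z$.

For small $\eta>0$, the supersolution $\chi=\varphi+\psi-\eta$ satisfies $\chi\ge\gamma$ in $B$ and $\chi>R$ on $\partial B$. But $\chi(z)=R(z)-\eta$, which contradicts (b). ∎

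The next lemma is the oscillation decay with a supersolution as the error term.

**Lemma 3.4.** Let $B_r\subset D$ and $m(s)=\inf_{B_s}R$. Suppose that $\varphi\in\mathcal S(B_r)$, $\varphi\ge0$ and $\varphi+m(r)\ge\gamma$ in $B_r$. Put
$$\omega(s)=\sup_{B_s}\big(R-\varphi-m(s)\big)^+.$$
Then $\omega(s)\le C(s/r)^\alpha\omega(r)$ for $0<s\le r$, where $\alpha=\alpha(n,\lambda,\Lambda)>0$.

*Proof.* Fix $s\le r$. Since $\varphi+m(s)\ge\gamma$, Lemma 3.3(c) shows that $w=(R-\varphi-m(s))^+$ is a Pucci subsolution in $B_s$. Hence
$$v_1=R-m(s),\qquad v_2=\omega(s)-w$$
are nonnegative and both satisfy (3.1) in $B_s$. Since $\varphi\ge0$, we have $w\le v_1$, that is, $v_1+v_2\ge\omega(s)$. With $a_i=\inf_{B_{s/2}}v_i$, it follows that
$$\omega(s)\le C\big([v_1]_{B_{s/2}}+[v_2]_{B_{s/2}}\big)\le C(a_1+a_2).$$
Now $m(s/2)=m(s)+a_1$ and $\sup_{B_{s/2}}w=\omega(s)-a_2$. Therefore
$$\omega(s/2)=\big(\omega(s)-a_1-a_2\big)^+\le(1-c)\,\omega(s).$$
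Since $\omega$ is nondecreasing, iteration gives the claim. ∎

**Lemma 3.5.** For $B_r\subset D$ and $0<s\le r$,
$$\operatorname*{osc}_{B_s}R\le\operatorname*{osc}_{B_r}\gamma+C(s/r)^\alpha\operatorname*{osc}_{B_r}R.\tag{3.3}$$
If $\gamma$ is continuous in an open set $D'\subset D$, then $R\in\mathcal S(D')$, and $R$ is a solution in $D'\cap\{R>\gamma\}$.

*Proof.* Taking $\varphi\equiv\operatorname{osc}_{B_r}\gamma$ in Lemma 3.4 gives (3.3). So $R$ is continuous in $D'$. On each compact subset of $D'$ it is then a uniform limit of finite minima of admissible functions. Thus $R\in\mathcal S(D')$.

Suppose that $z\in D'$, $R(z)>\gamma(z)$, and $\psi\in W^{2,n}$ touches $R$ from above at $z$ with $F(D^2\psi,x)\le-\epsilon$ a.e. nearby. Choose a small $a>0$, then a small ball $B$ centered at $z$, then a small $\eta>0$. The function $\chi=\psi+a|x-z|^2-\eta$ contradicts Lemma 3.3(b). ∎

Extend $g$ continuously to $\mathbb R^n$ without changing its maximum or minimum, and set
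$$g_i=g-i\operatorname{dist}(\cdot,\Omega^c).$$

**Lemma 3.6.** The functions $R_i=R(g_i,\Omega)$ decrease to $\overline Hg$ locally uniformly in $\Omega$. The function $\overline Hg$ is a solution, with $\min g\le\overline Hg\le\max g$. For every $\varphi\in\mathcal S(\Omega)$, the function $(\overline Hg-\varphi)^+$ is a Pucci subsolution in $\Omega$.

*Proof.* The bounds follow from the minimum principle and the fact that constants are solutions. By Lemma 3.5, $R_i$ belongs to the class defining $\overline Hg$. Conversely, if $\varphi$ belongs to that class and $\eta>0$, then $\varphi+\eta\ge g_i$ in $\Omega$ for large $i$. Hence $R_i\downarrow\overline Hg$.

On any ball $B\Subset\Omega$ we have $g_i\to-\infty$ uniformly. For large $i$, the functions $R_i$ are therefore solutions in $B$ by Lemma 3.5, and they are locally equicontinuous by Lemma 3.4 with $\varphi=0$. Lemma 3.3(c) also applies in $B$ to any given $\varphi\in\mathcal S(\Omega)$. All the conclusions pass to the limit. ∎

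By duality, $\underline Hg$ is a solution as well.

## 4. The Wiener criterion

**Theorem 4.1.** Let $F$ satisfy (1.2), let $\Omega$ be bounded and open, and let $x_0\in\partial\Omega$.

(i) The inequality $\liminf_{x\to x_0}\overline Hg(x)\ge g(x_0)$ holds for every $g\in C(\partial\Omega)$ if and only if $W^h_F(x_0)=\infty$ for every $h>0$.

(ii) The inequality $\limsup_{x\to x_0}\underline Hg(x)\le g(x_0)$ holds for every $g\in C(\partial\Omega)$ if and only if $W^h_{F^*}(x_0)=\infty$ for every $h>0$.

(iii) The point $x_0$ is regular if and only if
$$W^h_F(x_0)=W^h_{F^*}(x_0)=\infty\quad\text{for every }h>0.\tag{4.1}$$

**Remark 4.2.** For homogeneous $F$ independent of $x$, the Harnack inequality makes our capacity comparable to the value of the potential at any point of $\partial B_{3r/2}$. This is the type of capacity used in [LL], and the sufficiency argument is the classical one. The new part is necessity under (1.2) alone. We know of no earlier proof of it for general Isaacs operators, even those independent of $x$.

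**Remark 4.3.** The two sums can behave differently. Let $\Omega=B_1\setminus\{0\}$ and $\Lambda/\lambda>n-1$. Comparison with the radial solutions $1-c|x|^{1-(n-1)\lambda/\Lambda}$ gives $W_{\mathcal M^+}(0)=\infty$. The radial solution $|x|^{1-(n-1)\Lambda/\lambda}$ gives $\operatorname{cap}_{\mathcal M^-}(\{0\};0,r)=0$, so $W_{\mathcal M^-}(0)<\infty$.

The key step is the following estimate. It plays the role of the Wolff potential bound in [KM].

**Lemma 4.4.** Let $E$ be closed, let $h,\rho>0$, and put $r_k=2^{-k}\rho$. Then
$$(V^h_{E,\rho})_*(x_0)\le C\sum_{k\ge0}\operatorname{cap}^h_F(E;x_0,r_k).$$

*Proof.* Write $V=V^h_{E,\rho}$ and let $\gamma$ be its obstacle. Put
$$c_k=\operatorname{cap}^h_F(E;x_0,r_k),\qquad m_k=\inf_{B_{r_k}}V,\qquad\delta_k=m_{k+1}-m_k\ge0.$$
Then $m_0=c_0$ and $V_*(x_0)=m_0+\sum_k\delta_k\le h$.

Fix $k$, and let $\varphi$ be admissible for $V^h_{E,r_k}$. Then $\varphi\ge0$ and $\varphi\ge\gamma$ in $B_{r_k}$. By Lemma 3.3(c), $w=(V-\varphi-m_k)^+$ is a Pucci subsolution in $B_{r_k}$. Also $w\le V-m_k$. Using (3.2) and then Lemma 3.3(a), we obtain
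$$\sup_{B_{r_{k+1}}}w\le C[V-m_k]_{B_{3r_k/4}}\le C\inf_{B_{r_{k+1}}}(V-m_k)=C\delta_k.$$
Apply Lemma 3.4 in $B_{r_{k+1}}$ with this $\varphi$. For every $N\ge1$,
$$V-m_{k+N}\le\varphi+C2^{-\alpha N}\delta_k\quad\text{in }B_{r_{k+N}}.$$
Fix $N=N(n,\lambda,\Lambda)$ with $C2^{-\alpha N}\le\frac12$, and take the infimum over $B_{r_{k+N+1}}$. This gives
$$\delta_{k+N}\le\tfrac12\delta_k+\inf_{B_{r_{k+N+1}}}\varphi.$$
Since $N$ is fixed, (3.1) in $B_{2r_k}$ yields
$$\inf_{B_{r_{k+N+1}}}\varphi\le C[\varphi]_{B_{r_k}}\le C\inf_{B_{r_k}}\varphi.\tag{4.2}$$
Minimizing over $\varphi$, we arrive at
$$\delta_{k+N}\le\tfrac12\delta_k+Cc_k.\tag{4.3}$$

The argument for (4.2), applied to $V$ through Lemma 3.3(a), gives $m_N\le Cm_0$. Summing (4.3) over $k$ now gives
$$\sum_{k\ge0}\delta_k\le Cc_0+\frac12\sum_{k\ge0}\delta_k+C\sum_{k\ge0}c_k.$$
The sum $\sum\delta_k$ is finite, so its multiple on the right can be absorbed. ∎

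**Proof of Theorem 4.1.** We prove (i), centering all balls at $x_0$.

*Necessity.* Suppose that $W^h_F(x_0)<\infty$ for some $h$. By Lemma 4.4 there is a dyadic $\rho$ such that $V=V^h_{\Omega^c,\rho}$ satisfies $V_*(x_0)\le h/2$. Let
$$g(x)=h\big(1-|x-x_0|^2/\rho^2\big).$$
This function is a supersolution in $\mathbb R^n$, and it is negative outside $\overline B_\rho$.

If $\varphi$ is admissible for $V$, define $\Phi=\min(\varphi,g)$ in $B_{2\rho}$ and $\Phi=g$ elsewhere. Then $\Phi=g$ outside $\overline B_\rho$, so $\Phi\in\mathcal S(\mathbb R^n)$. Moreover $\Phi=g$ on $\Omega^c$. Hence $\overline Hg\le V$ in $\Omega\cap B_{2\rho}$. Points of $B_\rho$ where $V<h$ lie in $\Omega$, so
$$\liminf_{x\to x_0}\overline Hg(x)\le h/2<h=g(x_0).$$

*Sufficiency.* Fix $g$ and $h>0$. Choose $l$ such that $g\ge t:=g(x_0)-h$ on $\partial\Omega\cap B_{2^{-l}}$. Let $\varphi$ belong to the class defining $\overline Hg$, and let $\tilde\varphi\in\mathcal S(B_{2^{-l}})$ be the extension of $\min(\varphi,t)$ from Lemma 3.1(d). The numbers $m_k=\inf_{B_{2^{-k}}}\tilde\varphi$, $k\ge l$, increase and lie in $[\min g-h,\,t]$.

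If $m_k\le t-h$, then $\tilde\varphi-m_k$ is admissible for $V^h_{\Omega^c,2^{-k-1}}$. Thus
$$m_{k+1}\ge m_k+\operatorname{cap}^h_F(\Omega^c;x_0,2^{-k-1}).$$
As the series diverges, $m_k>t-h$ for some $k$ that does not depend on $\varphi$. So $\overline Hg\ge g(x_0)-2h$ in $\Omega\cap B_{2^{-k}}$. Since $h$ is arbitrary, (i) follows.

Part (ii) is (i) for $F^*$. Part (iii) follows from (i), (ii) and the inequality $\overline Hg\le\underline Hg$. That inequality is Theorem 5.1 below, whose proof does not use this section. ∎

## 5. Resolutivity

**Theorem 5.1.** Let $F$ satisfy (1.2). For every bounded open $\Omega$ and every $g\in C(\partial\Omega)$,
$$\overline Hg\le\underline Hg.$$
If the comparison principle holds in $\Omega$, then $\overline Hg=\underline Hg$.

**Remark 5.2.** Without comparison the inequality can be strict, by the nonuniqueness in [N]. Resolutivity is due to Wiener for the Laplacian and to Kilpeläinen for quasilinear equations in divergence form; see [HKM, Chapter 9]. We borrow the use of obstacle problems from that theory. Its Sobolev space arguments are unavailable here, and we replace them by a strong maximum principle across $\partial\Omega$.

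**Lemma 5.3.** Let $z\in\partial\Omega$, and let $\varphi\in\mathcal S(\Omega)$ be bounded with $\liminf_{x\to z}\varphi(x)>g(z)$. Put $w=(\overline Hg-\varphi)^+$ in $\Omega$ and $w=0$ outside $\Omega$. Let $S(r)=\sup_{B_r(z)}w$. Then, for all small $r$,
$$[S(r)-w]_{B_{r/2}(z)}\le C\big(S(r)-S(r/2)\big).\tag{5.1}$$

*Proof.* Let $\Omega_j=\{\operatorname{dist}(\cdot,\Omega^c)>1/j\}$ and $R_{ij}=R(g_i,\Omega_j)$. For fixed $i$, these functions increase with $j$ and lie between $g_i$ and $R_i$. They are locally equicontinuous by (3.3). Their limit is a supersolution above $g_i$ in $\Omega$, so it equals $R_i$. By Lemma 3.6, we can choose $j(i)\uparrow\infty$ so that $u_i=R_{i,j(i)}$ converges to $\overline Hg$ locally uniformly in $\Omega$.

Each $y\in\partial\Omega_j$ has an exterior ball $B_s(y')$ whose closure meets $\overline\Omega_j$ only at $y$. For $q=(n-1)\Lambda/\lambda$, any $\eta>0$ and large $A$, the function
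$$g_i(y)+\eta+A\big(s^{-q}-|x-y'|^{-q}\big)$$
is admissible for $R_{ij}$. Hence $\limsup u_i\le g_i\le g$ on $\partial\Omega_{j(i)}$.

Take $r$ so small that $\varphi>g$ in $\Omega\cap B_r(z)$. Define $w_i=(u_i-\varphi)^+$ in $\Omega_{j(i)}\cap B_r$ and $w_i=0$ in the rest of $B_r$. This function vanishes near $\partial\Omega_{j(i)}\cap B_r$. By Lemma 3.3(c), it is a Pucci subsolution in all of $B_r$. The $w_i$ are uniformly bounded and converge to $w$ pointwise.

Apply (3.2) to $(w_i-S(r))^+$. By dominated convergence, $w_i\le S(r)+\eta_i$ in $B_{3r/4}$ with $\eta_i\to0$. Then (3.1) gives, for every $y\in B_{r/2}$,
$$[S(r)+\eta_i-w_i]_{B_{r/2}}\le C\big(S(r)+\eta_i-w_i(y)\big).$$
Let $i\to\infty$ and take the infimum over $y$. ∎

**Proof of Theorem 5.1.** Write $u=\overline Hg$ and $v=\underline Hg$. Suppose that $\sigma=\sup_\Omega(u-v)>0$. The set
$$T=\Big\{z\in\overline\Omega:\ \limsup_{\Omega\ni x\to z}(u-v)(x)=\sigma\Big\}$$
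is compact and nonempty. We obtain a contradiction by showing that it is open in $\mathbb R^n$.

By Lemma 3.6, $(u-v)^+$ is a Pucci subsolution in $\Omega$. So (3.1) shows that every point of $T\cap\Omega$ is interior to $T$. Now let $z\in T\cap\partial\Omega$.

**Case 1:** $\liminf_{x\to z}v>g(z)-\sigma$. Choose $\sigma'\in(0,\sigma)$ with $\liminf_{x\to z}v+\sigma'>g(z)$, and apply Lemma 5.3 with $\varphi=v+\sigma'$. Here $S(r)=\sigma-\sigma'$ for all $r$. By (5.1), $w=\sigma-\sigma'$ a.e. near $z$. So almost every point near $z$ lies in $\Omega$ and satisfies $u-v=\sigma$. Hence $T$ contains a neighborhood of $z$.

**Case 2:** $\limsup_{x\to z}u<g(z)+\sigma$. This is Case 1 for $F^*$ and $-g$.

**Case 3:** neither inequality holds. Apply Lemma 5.3 with $\varphi\equiv g(z)+\sigma/4$. Then $S(r)$ has a limit of at least $3\sigma/4$ as $r\to0$, and the right side of (5.1) tends to zero. Hence the set $\{x\in\Omega:u>g(z)+\sigma/2\}$ has Lebesgue density one at $z$. By duality, so does $\{x\in\Omega:v<g(z)-\sigma/2\}$. At a common point of these sets $u-v>\sigma$. So this case cannot occur.

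This proves $\overline Hg\le\underline Hg$. The comparison principle gives the reverse inequality directly. ∎

**Corollary 5.4.** If (4.1) holds at every point of $\partial\Omega$, then (1.1) has a solution in $C(\overline\Omega)$ for every $g\in C(\partial\Omega)$. Under the comparison principle, the converse also holds.

*Proof.* In the first case $\overline Hg$ is such a solution. Conversely, a solution $u\in C(\overline\Omega)$ belongs to both Perron classes, so $\overline Hg\le u\le\underline Hg$. Under comparison all three agree, and every boundary point is regular. ∎

## 6. The Kellogg property

**Theorem 6.1.** Let $F$ be homogeneous. Then $\{x\in\partial\Omega:W_F(x)<\infty\}$ is contained in a countable union of compact $F$-polar sets. Consequently, the irregular points are covered by countably many compact sets, each polar for $F$ or for $F^*$.

**Remark 6.2.** The proof adapts the classical Evans–Vasilesco continuity principle, with Lemma 3.2 in place of the potential kernel.

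*Proof.* Call a set *negligible* if countably many compact $F$-polar sets cover it. For a ball $B$ with rational center and radius, let $2B$ be its concentric double and put
$$U_B=R(\mathbf 1_{\Omega^c\cap\overline B},2B),\qquad S_B=\{x\in\partial\Omega\cap\overline B:\ (U_B)_*(x)\le1/2\}.$$
The set $S_B$ is compact. If $W_F(x)<\infty$, Lemma 4.4 gives $\rho$ such that the potential $V_{\Omega^c,\rho}$ centered at $x$ satisfies $(V_{\Omega^c,\rho})_*(x)\le1/2$. If $x\in B$ and $2B\subset B_\rho(x)$, then $U_B\le V_{\Omega^c,\rho}$, so $x\in S_B$. It therefore suffices to show that each $S_B$ is negligible.

Let $Z$ be the set of points of $S_B$ that have no negligible relative neighborhood in $S_B$. Then $Z$ is compact, and $S_B\setminus Z$ is negligible by the Lindelöf property. Suppose that $Z\ne\emptyset$, and put $V=R(\mathbf 1_Z,2B)\le U_B$. Since $V_*\le1/2$ on $Z$, the set $Z$ has empty interior. By Baire's theorem, the lower semicontinuous function $V_*|_Z$ has a point of continuity $z$. Let $a=V_*(z)\le1/2$.

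We claim that
$$\limsup_{y\to z,\ y\notin Z}V(y)\le a.\tag{6.1}$$
Given $\eta>0$, choose $B_s(z)\subset2B$ such that $V\ge a-\eta$ in $B_s(z)$ and $V_*\le a+\eta$ on $Z\cap B_s(z)$. For $y\in B_{s/8}(z)\setminus Z$, let $z'\in Z$ be a nearest point and $d=|y-z'|$. Then $B_{4d}(z')\subset B_s(z)$, and Lemma 3.3(a) gives
$$[V-a+\eta]_{B_{2d}(z')}\le C\big(V_*(z')-a+\eta\big)\le C\eta.$$
By Lemma 3.3(c), $(V-a)^+$ is a Pucci subsolution in $B_d(y)\subset B_{2d}(z')$. Thus (3.2) yields $V(y)\le a+C\eta$, which proves (6.1).

Choose $D'=B_{2r}(z)\subset2B$ such that $V\le3/4$ in $D'\setminus Z$. Put $Z'=Z\cap\overline B_r(z)$ and $V'=R(\mathbf 1_{Z'},D')\le V$. The function $V'$ is continuous off $Z'$, and $Z$ has empty interior. Hence $V'\le3/4$ in $D'\setminus Z'$. Also $V'\to0$ on $\partial D'$, because $(4r^2-|x-z|^2)/(3r^2)$ is admissible.

Let $\varphi$ be admissible for $V'$. By homogeneity and Lemma 3.3(c), $(V'-\frac34\varphi)^+$ is a Pucci subsolution in $D'\setminus Z'$. It tends to zero on the boundary of this set, so it vanishes. Taking the infimum over $\varphi$ gives $V'\le\frac34V'$ in $D'\setminus Z'$. Thus $Z'$ is polar. But then $S_B\cap B_r(z)\subset Z'\cup(S_B\setminus Z)$ is negligible, which contradicts $z\in Z$. ∎

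## 7. Equations in general forms

Let $F$ be homogeneous. Consider $G(D^2u,Du,u,x)=0$, with supersolutions defined as in Definition 2.1. Assume that for every $K>0$ there are $\mu>0$ and $f\in L^n_{\rm loc}$ such that
$$|G(M,p,s,x)-F(M,x)|\le\mu|p|^2+f(x)\quad\text{for }|s|\le K.\tag{7.1}$$
This covers the natural growth structure of [LWZ] when the principal part is homogeneous, $b\in L^{2n}$, and $c$ and $G(0,0,0,\cdot)$ belong to $L^n$. Such equations need not be solvable, so we state the result as an a priori estimate.

**Theorem 7.1.** For $x_0\in\partial\Omega$, the following are equivalent.

(a) $W_F(x_0)=\infty$.

(b) For all $r,K,\eta>0$ there is $\delta>0$ with this property: every supersolution $u$ of $G=0$ in $\Omega\cap B_r$, with $|u|\le K$ and $\liminf u\ge0$ on $\partial\Omega\cap B_r$, satisfies $u\ge-\eta$ in $\Omega\cap B_\delta$.

Moreover, if $2^{-l}\le r$ and $k>l$, every such $u$ satisfies
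$$u\ge-C\exp\Big(-\sum_{j=l+1}^k\operatorname{cap}_F(\Omega^c;x_0,2^{-j})\Big)-C2^{-l}\|f\|_{L^n(B_{2^{-l}})}\quad\text{in }\Omega\cap B_{2^{-k}},\tag{7.2}$$
where $C$ depends also on $\mu$ and $K$.

**Remark 7.2.** Subsolutions are governed by $F^*$ in the same way. Adding a constant to $u$ preserves (7.1), so the theorem applies to any continuous boundary data. The exponential substitution below is standard; see [S].

*Proof.* Put $\kappa=\mu/\lambda$ and $T(s)=(1-e^{-\kappa s})/\kappa\le s$. For $\psi\in W^{2,n}_{\rm loc}$ we have $T(\psi)\in W^{2,n}_{\rm loc}$, and homogeneity gives
$$F(D^2T(\psi),x)\le T'(\psi)\big(F(D^2\psi,x)-\mu|D\psi|^2\big)\quad\text{a.e.}\tag{7.3}$$
The function $T$ is increasing, and its inverse also preserves $W^{2,n}_{\rm loc}$. So (7.3) can be used on test functions.

By [CCKS, Corollary 3.10], there is $\zeta_\rho\in W^{2,n}_{\rm loc}(B_\rho)\cap C(\overline B_\rho)$ with
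$$\mathcal M^+(D^2\zeta_\rho)=-f,\qquad0\le\zeta_\rho\le C\rho\|f\|_{L^n(B_\rho)}.$$

Let $u$ be as in (b), and let $\rho=2^{-l}$. By (7.1) and (7.3),
$$v=T(u)+e^{\kappa(K+1)}\zeta_\rho\in\mathcal S(\Omega\cap B_\rho).$$
Extend $\min(v,0)$ by zero, and let $m_j$ be its infimum over $B_{2^{-j}}$. Then $T(-K)\le m_l\le0$. If $m_j<0$, subtracting $m_j$ and dividing by $|m_j|$ gives an admissible function at radius $2^{-j-1}$. Hence
$$|m_{j+1}|\le\big(1-\operatorname{cap}_F(\Omega^c;x_0,2^{-j-1})\big)|m_j|.$$
Iterating and using $u\ge T(u)$ proves (7.2). Choosing first $l$ and then $k$ large shows that (a) implies (b).

Now suppose that $W_F(x_0)<\infty$, and take $\mu,f$ corresponding to $K=1$. By Lemma 4.4, we can fix $\rho$ with $(V_{\Omega^c,\rho})_*(x_0)\le1/2$ and $e^{3\kappa}\zeta_\rho\le1/4$. For any $\delta\in(0,\rho)$ there is an admissible $\varphi\le1$ with $\inf_{\Omega\cap B_\delta}\varphi\le2/3$. In $B_\rho$, put
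$$v=1+\varphi+e^{3\kappa}\zeta_\rho\in[1,9/4],\qquad u=T(v)-T(2).$$
Then $|u|\le1$, and $u\ge0$ on $\partial\Omega\cap B_\rho$. Since $e^{-3\kappa}\le T'\le1$ on $[0,3]$, (7.1) and (7.3) give
$$G(D^2u,Du,u,x)\le T'(v)F(D^2v,x)+f\le0$$
in the viscosity sense. However,
$$\inf_{\Omega\cap B_\delta}u\le T(23/12)-T(2)<0,$$
and this bound does not depend on $\delta$. So (b) fails. ∎

## 8. The Lebesgue spine

Every supersolution for $F$ or $F^*$ is one for $\mathcal M^-$. Hence $W^h_F$ and $W^h_{F^*}$ are at least $hW_{\mathcal M^-}$. By Theorem 4.1, *a point is regular for all operators satisfying (1.2) if and only if $W_{\mathcal M^-}=\infty$ there*. The same condition characterizes regularity for either Pucci operator. We evaluate it in the classical example.

**Theorem 8.1.** Let $n\ge3$ and $\beta=(n-2)\Lambda/\lambda-1>0$. Let $\theta:(0,1]\to(0,1]$ be continuous and nondecreasing, and put
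$$\Omega=B_1\setminus\overline{\{(x',x_n):0<x_n\le1,\ |x'|\le x_n\theta(x_n)\}}.$$
The origin is regular for $\mathcal M^\pm$ if and only if
$$\int_0^1\theta(t)^\beta\,\frac{dt}t=\infty.$$

**Remark 8.2.** For $\lambda=\Lambda$ and $n\ge4$, this is the classical test for a thorn.

*Proof.* It suffices to show that, for $r\le1/2$,
$$c\,\theta(r/4)^\beta\le\operatorname{cap}_{\mathcal M^-}(\Omega^c;0,r)\le\theta(r)^\beta.$$
The upper bound follows from the admissible function $\min\{1,(r\theta(r)/|x'|)^\beta\}$.

For the lower bound, rescale $B_r$ to $B_1$. Put $\rho=|x'|$, $t=4x_n-2$ and $a=\theta(r/4)/4$. Any admissible $\varphi$ satisfies $\varphi\ge1$ on $\{\rho\le a,\ |t|\le1\}$. With $\nu=\min(\beta,1)/2$, define
$$w=\rho^{-\beta}\big(1-t^2-A\rho^\nu\big).$$
For large $A$, the set $\{w>0\}$ lies in $\{\rho<1/4,\ |t|<1\}\subset B_1$. On this set $w_{\rho\rho}>0>w_\rho$, so
$$\mathcal M^-(D^2_{x'}w)=\lambda\Big(w_{\rho\rho}+\frac{\beta+1}\rho w_\rho\Big)=\lambda A\nu(\beta-\nu)\rho^{\nu-\beta-2}.$$
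The other entries of $D^2w$ are bounded by $C\rho^{-\beta-1}$, independently of $A$. Fix $A$ so large that $\mathcal M^-(D^2w)>0$ in $\{w>0\}$.

The definition of a supersolution now gives $\varphi\ge a^\beta w$ in $\{w>0,\ \rho>a\}$. Thus $\varphi\ge ca^\beta$ on a fixed ball in $B_1$, and (3.1) yields $\inf_{B_1}\varphi\ge ca^\beta$. ∎
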